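# The Kodaira dimension of subvarieties of Siegel modular varieties

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every Hodge generic subvariety of $\mathcal A_g$ of dimension at least $7g$ is of general type, and that $8g$ suffices for any polarisation. No level structure is needed. An arbitrary subvariety dominates a variety of general type with fibres of dimension $O(g\log\log g)$. In particular, a unirational family of $g$-dimensional abelian varieties has $O(g\log\log g)$ moduli. The earlier general type theorems required dimension $g^2/2-O(g)$.

## 1. Introduction

Let $\mathfrak S_g$ be the Siegel upper half space and let $\Gamma\subset\mathrm{Sp}(2g,\mathbb Q)$ be an arithmetic subgroup. Put $\mathcal A_\Gamma=\Gamma\backslash\mathfrak S_g$, and write $\mathcal A_g$ if $\Gamma=\mathrm{Sp}(2g,\mathbb Z)$. These spaces include the coarse moduli spaces of abelian varieties with a polarisation of any type, with or without level structure.

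Subvarieties are closed and irreducible, and their Kodaira dimension is that of a smooth projective model. A subvariety is *Hodge generic* if it lies in no proper special subvariety. This holds as soon as one of its points has Mumford–Tate group $\mathrm{GSp}_{2g}$.

By Tai, Freitag and Mumford, $\mathcal A_g$ is of general type for $g\ge7$. It is unirational for $g\le5$, and a preprint of Wang [Wa] shows that $\kappa(\mathcal A_6)=0$. For arbitrary polarisations, general type was proved by Tai [Ta] for $g\ge16$ and by Horinaga and Maeda [HM] for $g=12$. Schellhammer [Sh] proved it for $g\ge3$ and coprime polarisations after adding an explicit level structure.

Thus, for large $g$, the general abelian variety does not occur in a family with free parameters. To learn how many moduli such a family can have, one must study subvarieties. Freitag [Fr] began this study with divisors. Weissauer [We] proved that subvarieties of $\mathcal A_g$ of codimension at most $g-13$ are of general type, and Cadorel [Ca] improved this to $g-12$. For the analogous question on $\mathcal M_g$ see [Fa].

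The product locus $\mathcal A_1\times\mathcal A_{g-1}$ is uniruled and has codimension $g-1$, so little more can be said about all subvarieties of a given codimension. We show that, once special subvarieties are taken into account, the *dimension* need only be linear in $g$.

> **Theorem A.** Let $Z\subset\mathcal A_\Gamma$ be Hodge generic. If $\dim Z\ge8g$, then $Z$ is of general type. If $\Gamma\subset\mathrm{Sp}(2g,\mathbb Z)$, then $\dim Z\ge7g$ suffices.

For arbitrary subvarieties, let $\varphi$ be Euler's function and put
$$\rho(g)=\max\{m/\varphi(m):\varphi(m)\le3g^2\},\qquad b(g)=130\,g\,\rho(g)=O(g\log\log g).$$

> **Theorem B.** Every subvariety $Z\subset\mathcal A_\Gamma$ has a dominant rational map to a variety $Z'$ of general type, possibly a point, with $\dim Z-\dim Z'\le b(g)$. If the connected algebraic monodromy group $H$ of $Z$ is $\mathbb Q$-simple and $\dim Z>b(g)$, then $Z$ itself is of general type. If $H(\mathbb R)$ has no compact factor, $b(g)$ can be replaced by $Cg$ with an absolute constant $C$.

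The hyperelliptic locus is unirational and Hodge generic of dimension $2g-1$. So Theorem A is sharp up to a constant factor, and Theorem B is sharp up to a factor $O(\log\log g)$.

The proof has four steps.

1. Theta constants bound the cusps by the Hodge class. This follows Weissauer [We], with Zarhin's trick [Za] for non-principal polarisations. The constant that appears is the tropical moment of [dJS].
2. The Ax–Schanuel theorem [MPT], combined with the symplectic form on nilpotent orbits, shows that a general conormal space of $Z$ contains no tensor of small rank. Ax–Schanuel has been applied to other infinitesimal questions on $\mathcal A_g$ in [ACZ] and [GMST].
3. The Chow form of the variety of tensors of small rank therefore restricts to a non-zero holomorphic tensor on $Z$, in the spirit of [Fr]. Farkas and Rimányi [FR] used rank loci of quadrics to construct divisors on moduli spaces of curves and K3 surfaces.
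4. An analogue of the Reid–Tai age shows that this tensor has no poles along the branch divisors, however singular $Z$ is.

We write $\mathbf e(x)=\exp(2\pi ix)$, and $\|x\|$ for the distance from $x$ to $\mathbb Z$. An inequality $A\ge B$ of real divisor classes means that $A-B$ is pseudo-effective.

## 2. Vanishing on the boundary

### 2.1 Monodromy and models

Fix $Z\subset\mathcal A_\Gamma$ of positive dimension and put $V=\mathbb Q^{2g}$. Let $\tilde Z\subset\mathfrak S_g$ be an irreducible component of the preimage of $Z$, with stabiliser $\Gamma_Z\subset\Gamma$. Let $H$ be the identity component of the Zariski closure of $\Gamma_Z$. We use the following facts; see [An, Theorem 1] and [Mo, §3].

- The group $H$ is semisimple, and normal in the Mumford–Tate group of a very general point of $\tilde Z$. In particular, $Z$ is Hodge generic if and only if $H=\mathrm{Sp}_{2g}$.
- The set $\tilde Z$ lies in one orbit $D$ of $H(\mathbb R)^+$, and $D$ is a Hermitian symmetric domain.
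- If $\mathfrak h=\bigoplus_{i\in I_0}\mathfrak h_i$ is the decomposition of $\operatorname{Lie}H$ into $\mathbb Q$-simple *factors*, then $D=\prod D_i$ with $\dim D_i>0$.

**Notation 2.1.** The simple ideals $\mathfrak h_\sigma$ of $\mathfrak h_i\otimes\mathbb C$ are the *places* of $\mathfrak h_i$. They form one Galois orbit $\Sigma_i$. Each is defined over $\mathbb R$, and is compact or non-compact according to its real form.

For $J\subset I_0$ we have the corresponding $\mathfrak h_J$, $H_J$, $D_J$ and compact dual $\check D_J$. Let $d_J$ be the dimension of the image of $\tilde Z$ in $D_J$.

The Killing form identifies the cotangent space of $\check D_J$ at $x$ with the nilradical $P_x$ of the stabiliser of $x$. We usually omit $x$ and write $P=\bigoplus P_\sigma$, where $P_\sigma=0$ at compact places.

Fix a non-empty $\Gamma_Z$-stable subset $I\subset I_0$. For Theorem A only the case $I=I_0$, $D=\mathfrak S_g$ is needed. The image $\Gamma_I$ of $\Gamma_Z\cdot(\Gamma\cap H(\mathbb R)^+)$ in $\operatorname{Aut}(\mathfrak h_I)$ is arithmetic. Let $Z_I$ be the Zariski closure of the image of $\tilde Z$ in $\Gamma_I\backslash D_I$. Since $\Gamma_Z\backslash\tilde Z$ is birational to $Z$, there is a dominant rational map $Z\dashrightarrow Z_I$. It is birational if $I=I_0$.

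The group $\Gamma_I$ acts freely over a general point of $Z_I$. Indeed, the image of $\tilde Z$ is Zariski dense in $\check D_I$, because its closure is $H(\mathbb C)$-stable. An element fixing this image pointwise is therefore trivial on every non-compact place. Being rational, it is trivial.

Choose a smooth projective model $X$ of $Z_I$ and a simple normal crossing divisor whose complement maps to this free locus. The period map to $D_I$ extends over the components with trivial local monodromy. We discard those components and call the remaining divisor $\partial$.

**Definition 2.2: Cusps and branch divisors.** By the monodromy theorem [Sc], the local monodromy along a component of $\partial$ has a Jordan decomposition $\gamma^{-1}\exp N$. Here $\gamma$ is a rational automorphism of $\mathfrak h_I$ of finite order, and $N\in\mathfrak h_I$ is nilpotent. The component is a *branch divisor* if $\gamma\ne1$, and a *cusp* otherwise. We write $\partial=\partial_b+\partial_c$ accordingly.

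Kawamata's covering construction [Ka] gives a finite map $\pi:Y\to X$ such that $Y$ is smooth and $\pi^{-1}\partial$ has normal crossings. We can arrange that the monodromy of $Y^0=Y\setminus\pi^{-1}\partial$ lies in a neat arithmetic subgroup of $\Gamma\cap H_I(\mathbb R)^+$, identified with its image in $\Gamma_I$.

By the nilpotent orbit theorem [Sc], the spaces $P$ extend canonically to a bundle $\mathcal P=\bigoplus\mathcal P_\sigma$ on $Y$. Its structure group is the stabiliser of a point of $\check D_I$. It is the smallest piece of a Hodge filtration, so it is nef [Ka]. Its determinant is big, since $Y$ is generically finite onto its image in a Baily–Borel compactification [Mu].

### 2.2 Theta constants

**Proposition 2.3.** Consider a polarised integral variation of Hodge structure of weight one on $Y^0$, with unipotent local monodromy and Hodge class $\lambda$. Suppose that along every divisor lying over a cusp, with ramification index $k$, the monodromy is $1+kN$ with $N$ non-zero and integral. Then
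$$s\lambda\ge\pi^*\partial_c,$$
where $s=12$ if the polarisation is principal and $s=14.2$ in general.

*Proof.* Suppose first that the polarisation is principal, of genus $h$. For even $n$ and $a,b\in\frac1n\mathbb Z^h$ put
$$\vartheta_{a,b}(\tau)=\sum_{x\in a+\mathbb Z^h}\mathbf e\big(\tfrac12\tau[x]+x\cdot b\big).$$
The powers $\vartheta_{a,b}^{8n^2}$ depend only on $(a,b)$ modulo integers. By the transformation formula, they are permuted by $\mathrm{Sp}(2h,\mathbb Z)$ acting in weight $4n^2$.

Let $T_n$ be the set of classes $(a,b)$ for which $\vartheta_{a,b}$ is not identically zero on the universal cover of $Y^0$. The product of the corresponding powers is a non-zero section $F_n$ of $4n^2|T_n|\lambda$ on $Y^0$. For fixed $\tau$, the equation $\vartheta_{a,b}(\tau)=0$ says that $a\tau+b$ lies on the theta divisor, which is closed of measure zero. Hence $|T_n|/n^{2h}\to1$.

Near a general point of a boundary divisor $B=\{t=0\}$ of $Y$, a suitable symplectic basis gives
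$$\tau=\frac{\log t}{2\pi i}\,Q_B+\text{holomorphic}.$$
Here $Q_B$ is the positive semi-definite integral matrix describing the monodromy, and the usual frame of $\lambda$ extends across $B$. There are $t_0,\varepsilon>0$ with $\operatorname{Im}\tau\ge\frac1{2\pi}\log(t_0/|t|)\,Q_B+\varepsilon\mathbf 1$ for small $t$. Therefore
$$\vartheta_{a,b}=O\big(|t|^{m(Q_B,a)/2}\big),\qquad m(Q,a):=\min_{x\in a+\mathbb Z^h}Q[x].$$
So $F_n$ extends to $Y$. Dividing its divisor by its weight and letting $n\to\infty$, we obtain
$$\lambda\ge\sum_B\overline m(Q_B)\,B,\qquad \overline m(Q):=\int_{\mathbb R^h/\mathbb Z^h}m(Q,a)\,da.$$

Over a cusp we have $Q_B=kQ$ with $Q$ integral of some rank $j\ge1$. The number $\overline m(Q)$ is the mean of $|x|^2$ over the Voronoi cell of an integral lattice in $\mathbb R^j$. This cell has volume at least one. Comparison with the ball of volume one gives
$$\overline m(Q)\ge m_j:=\frac j{j+2}\cdot\frac{((j/2)!)^{2/j}}{\pi}.$$
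The $m_j$ increase with $j$, and $m_1=1/12$. This proves the principal case.

For an arbitrary polarised variation $\mathbb V$, the variation $(\mathbb V\oplus\mathbb V^\vee)^4$ has a principal polarisation [Za]. Its Hodge class is $8\lambda$, and its matrices $Q$ have rank at least $8$. Thus $8\lambda\ge m_8\,\pi^*\partial_c$, and $8/m_8=10\pi/24^{1/4}<14.2$. ∎

## 3. How to get from the ambient space to a subvariety

### 3.1 Conormal vectors of small rank

The stabiliser of a point has finitely many orbits on each $P_\sigma$, and they are cones.

**Definition 3.1: Rank cones.** A *rank cone* is a product $R=\prod R_\sigma\subset P$ over the non-compact places of $\mathfrak h_I$, where $R_\sigma$ is the closure of a non-zero orbit. By homogeneity it is defined at every point of $\check D_I$. Put $u_\sigma=\dim R_\sigma$. Let $u_J$ be the sum of the $u_\sigma$ over the non-compact places of $\mathfrak h_J$, and put $u=u_I$.

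For $D=\mathfrak S_g$ we have $P=\operatorname{Sym}^2E$, where $E\subset V_{\mathbb C}$ is the Hodge subspace. The rank cones consist of the tensors of rank at most $r$, for $1\le r\le g$. They have dimension
$$u(r)=rg-\binom r2.$$

We use the Ax–Schanuel theorem in the following form.

**Theorem 3.2** ([MPT, Theorem 1.1]). Let $\Gamma'\backslash D'$ be a connected Shimura variety. Let $W\subset\Gamma'\backslash D'$ and $\check W\subset\check D'$ be closed algebraic subsets. Let $L\subset D'\cap\check W$ be an irreducible analytic germ whose image lies in $W$ but in no proper weakly special subvariety. Then $\dim L\le\dim W-\operatorname{codim}\check W$.

On $Y^0$, the dual of the differential of the period map is a generically surjective map $\theta:\mathcal P\to\pi^*\Omega^1_X$. At a general point its kernel is the conormal space of $Z_I$.

**Theorem 3.3.** Let $R$ be a rank cone with $u_J\le d_J$ for all $J\subset I$. Then $\ker\theta\cap R=0$ at a general point.

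*Proof.* Suppose not. The condition is constructible and there are finitely many orbits. So, on a small smooth open piece $T$ of the image of $\tilde Z$ in $D_I$, there is a holomorphic conormal field $\xi(z)\in R\setminus\{0\}$ of constant orbit type.

If some components $\xi_i$ vanish, then $\xi$ is conormal to the projection of $T$ to the remaining factors. We replace $T$ by that projection, using a local section, and shrink $I$ accordingly. The $\Gamma_Z$-stability of $I$ plays no part in what follows. Thus we may assume that $\xi_i\ne0$ for every $i\in I$.

The vectors $c\,\xi(z)$, for $c\in\mathbb C^*$, lie in one adjoint orbit $\mathcal O=\prod\mathcal O_i$ of $H_I(\mathbb C)$. Put $u'_J=\frac12\dim\mathcal O_J$. By Kostant and Rallis [KR, Proposition 5], every orbit of the stabiliser in $\mathcal O_J\cap P$ has dimension $u'_J$. In particular $u'_J\le u_J$. Counting the pairs $(x,\xi')$ with $\xi'\in\mathcal O_J\cap P_x$ in two ways also gives
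$$\operatorname{codim}\{x\in\check D_J:\xi'\in P_x\}=u'_J\qquad(\xi'\in\mathcal O_J).\tag{1}$$

Consider the map
$$F:T\times\mathbb C^*\to\mathcal O,\qquad(z,c)\mapsto c\,\xi(z).$$
Locally we can write $(z,c\,\xi(z))=h\cdot(z_0,\xi_0)$ with a holomorphic map $h$ to $H_I(\mathbb C)$. That $\xi$ is conormal means $\langle\xi_0,h^{-1}dh\rangle=0$. Differentiating gives
$$\langle\xi_0,[h^{-1}dh,h^{-1}dh]\rangle=0.$$
So $F$ pulls the Kirillov symplectic form of $\mathcal O$ back to zero, and $F$ has rank at most $u'_I$.

Let $z\in T$ be very general. The fibre of $F$ through $(z,1)$ projects injectively to $T$. Its image contains an irreducible germ $L$ at $z$ with
$$\dim L\ge d_I+1-u'_I\ge1,$$
and $\xi(z)\in P_x$ for all $x\in L$.

Let $J\ne\emptyset$ be minimal with $L\subset D_J\times\{\mathrm{pt}\}$. A weakly special subvariety through $z$ is an orbit of a rational subgroup normalised by the Mumford–Tate group of $z$, and hence by $H_I$. It therefore has the form $D_{J'}\times\{\mathrm{pt}\}$. So $L$ lies in no proper weakly special subvariety of $D_J$.

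Choose a product of neat arithmetic groups acting on $D_I$, and let $Z^*$ be the Zariski closure of the image of $\tilde Z$ in the quotient. The image of $L$ lies in a general fibre of the projection of $Z^*$ to the factors in $I\setminus J$. This fibre has dimension $d_I-d_{I\setminus J}$. Theorem 3.2 and (1) now give
$$d_I+1-u'_I\le d_I-d_{I\setminus J}-u'_J.$$
Hence $d_{I\setminus J}<u'_{I\setminus J}\le u_{I\setminus J}$. This contradicts the hypothesis, also when $J=I$. ∎

**Example 3.4.** A Hodge generic $Z$ has a non-zero conormal vector of rank at most $r$ at its general point if and only if $\dim Z<u(r)$. One direction is Theorem 3.3, and the other is a dimension count. The Torelli locus has dimension $u(3)$, so we recover the classical fact that a general canonical curve lies on no quadric of rank $3$.

### 3.2 The Chow form

Let $e$ be the degree of $R$. The Chow form of $R$ is a polynomial of degree $e$ in the Plücker coordinates of a linear map $\ell:P\to\mathbb C^u$. It vanishes exactly when $\ker\ell\cap R\ne0$. The polynomials of degree $e$ in the Plücker coordinates form a $\mathrm{GL}(P)$-direct summand of $\operatorname{Sym}^e\Lambda^uP$. We thus obtain an element
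$$\mathrm{Ch}_R\in\operatorname{Sym}^e\Lambda^uP,$$
well defined up to a scalar.

Let $U\subset P$ be the tangent space of $R$ at a general point. Given a basis $(\xi_j)$ of $P$, call a set $S$ of $u$ indices *admissible* if the corresponding coordinates are linearly independent on $U$. Equivalently, they are algebraically independent on $R$. The following property is immediate.

> $(*)$ If $P'\subset P$ is spanned by some of the $\xi_j$, then every admissible set contains at least $\dim(U\cap P')$ of their indices.

**Definition 3.5: The $R$-age.** Let $\gamma$ act linearly on $P$ with finite order. Choose a basis with $\gamma\xi_j=\mathbf e(w_j)\xi_j$ and $0\le w_j<1$, and put
$$w_R(\gamma)=\min_{S\text{ admissible}}\ \sum_{j\in S}w_j.$$

For $R=P$ this is the Reid–Tai age. Let $P_{>t}$ be the span of the $\xi_j$ with $w_j>t$. Lemma 6.1 shows that
$$w_R(\gamma)=\int_0^1\dim(U\cap P_{>t})\,dt.\tag{2}$$
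So $w_R$ is independent of the basis, and it is additive over $\gamma$-stable sets of places. The definition also gives
$$w_R(\gamma^k)\le k\,w_R(\gamma)\qquad(k\ge1).\tag{3}$$

The element $\gamma$ of a branch divisor fixes a point $o\in\check D_I$, the limit Hodge filtration, as recalled in the next proof. Its $R$-age is taken on $P_o$.

**Theorem 3.6.** Suppose that $u_J\le d_J$ for all $J\subset I$, and that $w_R(\gamma)\ge1$ for every branch divisor. Then
$$\pi^*(K_X+\partial_c)\ \ge\ \mu:=\sum_{\sigma\text{ non-compact}}\frac{u_\sigma}{\dim P_\sigma}\,c_1(\mathcal P_\sigma).$$

*Proof.* The line spanned by $\mathrm{Ch}_R$ is stable under the structure group. It defines a line subbundle $\mathcal M\subset\operatorname{Sym}^e\Lambda^u\mathcal P$.

Take a basis of $P$ adapted to the places. Every admissible set has exactly $u_\sigma$ indices in $P_\sigma$. Apply Lemma 6.2 with weight $1$, and then $-1$, on $P_\sigma$ and weight $0$ elsewhere. It shows that $\mathrm{Ch}_R$ is homogeneous of degree $eu_\sigma$ in $P_\sigma$. The characters of the structure group are rationally generated by the $\det P_\sigma$, so $c_1(\mathcal M)=e\mu$.

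Near a general point of a component of $\pi^{-1}\partial$, write $\pi(t,y)=(t^k,y)$ and $t=\mathbf e(\eta/k)$. Put $\zeta=\mathbf e(1/k)$, and let $\Phi$ be the period map. By the nilpotent orbit theorem, $\Psi=\exp(-\eta N)\Phi$ is a holomorphic function of $(t,y)$ with values in $\check D_I$, also at $t=0$. It satisfies
$$\Psi(\zeta t,y)=\gamma^{-1}\Psi(t,y).$$
Thus $\gamma$ fixes $o=\Psi(0,0)$. Having finite order, it preserves some grading
$$\mathfrak h_I\otimes\mathbb C=P\oplus\mathfrak l\oplus P^-,\qquad P=P_o.\tag{4}$$

Write $\Psi=h\cdot o$ with $h(t,y)\in\exp P^-$. By uniqueness, $h(\zeta t,y)=\gamma^{-1}h(t,y)\gamma$. Let $(\xi_j)$ be an eigenbasis as in Definition 3.5. Then the $h\xi_j$ form a frame of $\mathcal P$ in which $\mathrm{Ch}_R$ is constant, and
$$\theta(h\xi_j)=\big\langle\xi_j,\ h^{-1}dh+\operatorname{Ad}(h^{-1})N\,d\eta\big\rangle.$$
This shows that $\theta$ extends to a map $\mathcal P\to\mathcal E:=\pi^*\Omega^1_X(\log\partial)$ in codimension one, and hence on all of $Y$.

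The substitution $t\mapsto\zeta t$ multiplies $\theta(h\xi_j)$ by $\mathbf e(w_j)$ and fixes the frame $d\eta,dy$ of $\mathcal E$. So $\theta(h\xi_j)$ is divisible by $t^{kw_j}$. By Lemma 6.2, the image of $\mathrm{Ch}_R$ is divisible by $t^{ke\,w_R(\gamma)}$. We therefore get a map
$$\mathcal M(e\,\pi^*\partial_b)\longrightarrow\operatorname{Sym}^e\Lambda^u\mathcal E\cong(\det\mathcal E)^{e}\otimes\big(\operatorname{Sym}^e\Lambda^{d_I-u}\mathcal E\big)^\vee.\tag{5}$$

This map is non-zero. Indeed, $\ker\theta\cap R=0$ at a general point by Theorem 3.3, so $\theta(R)$ is a closed cone of dimension $u$. A general linear map $\ell$ from the fibre of $\mathcal E$ to $\mathbb C^u$ then satisfies $\ker(\ell\theta)\cap R=0$.

Let $C\to Y$ be a smooth projective curve through a general point. The map $\mathcal P|_C\to\mathcal E|_C$ is generically surjective. Hence $\mathcal E|_C$ is nef, and so is $\operatorname{Sym}^e\Lambda^{d_I-u}\mathcal E|_C$. Every line subsheaf of the dual of this bundle has degree at most zero. Thus (5) gives
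$$(\mu+\pi^*\partial_b)\cdot C\le\pi^*(K_X+\partial)\cdot C.$$
A class of non-negative degree on all covering families of curves is pseudo-effective [BDPP]. ∎

## 4. Branching

We now bound the $R$-age from below. In each case we exhibit enough vectors of $U$ to apply $(*)$.

### 4.1 The Hodge generic case

**Lemma 4.1.** Let $\gamma\in\mathrm{Sp}(2g,\mathbb Q)\setminus\{\pm1\}$ have finite order and preserve a Lagrangian subspace $E\subset V_{\mathbb C}$. Let $R\subset\operatorname{Sym}^2E$ consist of the tensors of rank at most $r$, where $2\le r\le g$. Then $w_R(\gamma)\ge r/6$.

*Proof.* Here $U=K\cdot E$, where $K$ is spanned by general vectors $v_1,\dots,v_r\in E$.

Suppose first that $\gamma^2=1$. Both eigenspaces $E^\pm$ are non-zero. For $v\in K$, the vector
$$v_1\cdot\gamma v-v\cdot\gamma v_1=2(v_1^-v^+-v_1^+v^-)$$
lies in $U$ and has eigenvalue $-1$. It vanishes only if $v\in\mathbb Cv_1$. By (2), $w_R(\gamma)\ge(r-1)/2\ge r/6$.

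Now suppose that $\gamma^2\ne1$. Choose a basis of $E$ with $\gamma e_j=\mathbf e(\beta_j)e_j$. The eigenvalues $\mathbf e(\pm\beta_j)$ on $V$ include all primitive $m$-th roots of unity for some $m\ge3$. By Lemma 6.3, the points $\|\beta_j\|$ cut $[0,\frac12]$ into intervals of length at most $\frac13$.

Let $S$ be admissible for the basis $(e_je_l)$. To $\{j,l\}\in S$ attach a shortest arc from $\beta_j$ to $-\beta_l$ in $\mathbb R/\mathbb Z$. Its length $\|\beta_j+\beta_l\|$ is at most the weight of $e_je_l$. Let $c(t)$ be the number of these arcs that contain $t$ or $-t$. It suffices to show that $\int_0^{1/2}c(t)\,dt\ge r/6$.

Let $a<b$ be interior points of different intervals. Define the odd function $\psi=\mathbf 1_{(a,b)}-\mathbf 1_{(-b,-a)}$ on $\mathbb R/\mathbb Z$, and put $Ae_j=\psi(\beta_j)e_j$. The vectors $v\cdot Av$, for $v\in E$, span
$$P'=\langle e_je_l:\psi(\beta_j)\ne\psi(-\beta_l)\rangle.$$
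We may assume that $\psi(\beta_1)\ne0$. For each $j$, one of $e_j^2$ and $e_1e_j$ then lies in $P'$, so $\dim P'\ge g\ge r$. Hence the $r$ general vectors $v_k\cdot Av_k\in U\cap P'$ are independent.

By $(*)$, at least $r$ of the arcs have different values of $\psi$ at their ends. Each of them contains one of $\pm a,\pm b$. Thus
$$c(a)+c(b)\ge r.$$
Let $c_0$ be the minimum of $c$ on the interiors of the intervals. Outside an interval where it is attained, and so on a set of measure at least $\frac16$, we have $c\ge r-c_0$. Therefore
$$\int_0^{1/2}c(t)\,dt\ge\frac{r-c_0}6+\frac{c_0}3\ge\frac r6.\qquad∎$$

### 4.2 Other monodromy groups

We need two consequences of Satake's classification; see [De, §1.3].

- **(S1)** On each irreducible summand of $V_{\mathbb C}$, at most one non-compact place acts non-trivially.
- **(S2)** All places are classical. If $\dim P_\sigma>2\operatorname{rk}\mathfrak h_\sigma$, then $\mathfrak h_\sigma$ is $\mathfrak{sl}_n$, $\mathfrak{sp}_n$, or $\mathfrak{so}_n$ with $n\ge12$ even. It acts on $V_{\mathbb C}$ through copies of the trivial representation, the standard $n$-dimensional representation and its dual.

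Call a factor *standard* if it has a place with $\dim P_\sigma>2\operatorname{rk}\mathfrak h_\sigma$. By Galois conjugation, all its places then act as in (S2), with the same $n$.

At a non-compact place of such a factor, the standard representation has two Hodge components. Let $E'$ and $E''$ be the Hodge subspaces of this representation and its dual, labelled so that $p_\sigma:=\dim E'\le\dim E''=n-p_\sigma$. In the three cases,
$$P_\sigma=E'\otimes E'',\qquad \operatorname{Sym}^2E',\qquad\Lambda^2E',$$
with $E''=E'$ in the last two. In each case we write $v'\cdot v''$ for the product $E'\times E''\to P_\sigma$. At compact places put $p_\sigma=0$.

Given an integer $r=r_i\ge1$ for the factor $\mathfrak h_i$, let $R_\sigma$ be the set of sums $\sum_{k=1}^rv'_k\cdot v''_k$. Its general tangent space is
$$U_\sigma=K'\cdot E''+E'\cdot K'',$$
where $K'$ and $K''$ are spanned by the $v'_k$ and the $v''_k$. Put $r_\sigma=\min(r,p_\sigma)=\dim K'$. Then
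$$\frac{r_\sigma}{p_\sigma}\dim P_\sigma\le u_\sigma\le nr_\sigma.\tag{6}$$
The lower bound holds because $P_\sigma/(K'\cdot E'')$ is $(E'/K')\otimes E''$, $\operatorname{Sym}^2(E'/K')$ or $\Lambda^2(E'/K')$. The upper bound follows from $u_\sigma\le nr$ and $\dim P_\sigma\le np_\sigma$.

**Lemma 4.2.** Let $\delta$ act on $P_\sigma$ through automorphisms of finite order of $E'$ and $E''$, the same one if $E''=E'$ as above. Let $\chi$ be the largest $\|w\|$ such that $\mathbf e(w)$ is an eigenvalue of $\delta$ on $P_\sigma$. Then $w_{R_\sigma}(\delta)\ge r_\sigma\chi/8$.

*Proof.* Choose eigenbases $(e'_j)$ and $(e''_l)$, with eigenvalues $\mathbf e(\beta'_j)$ and $\mathbf e(\beta''_l)$. In the symmetric and alternating cases take the same basis twice. Form the bipartite graph with an edge $(j,l)$ whenever $e'_j\cdot e''_l\ne0$. It is complete bipartite, except that a perfect matching is missing in the alternating case, where $p_\sigma\ge6$. So at least $p_\sigma/2$ edges must be removed to disconnect it.

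Let $\psi$ be the indicator function of a half circle. Call an edge *cut* if $\psi(\beta'_j)\ne\psi(-\beta''_l)$, and let $P'$ be spanned by the products belonging to cut edges. If some edge is cut, then $\dim P'\ge p_\sigma/4$, since each basis vector belongs to at most two edges.

Put $A'e'_j=\psi(\beta'_j)e'_j$ and $A''e''_l=\psi(-\beta''_l)e''_l$. The vectors
$$A'v'\cdot v''-v'\cdot A''v''$$
span $P'$, and $r$ general ones among them lie in $U_\sigma$. By $(*)$, whenever some edge is cut, an admissible set $S$ contains at least $r_\sigma/4$ basis vectors of $P'$.

Now choose the half circle uniformly at random. Some edge is cut with probability at least $2\chi$. A basis vector of weight $w$ lies in $P'$ with probability at most $4w$. Taking expectations gives $4\sum_Sw\ge2\chi\cdot r_\sigma/4$. ∎

Put $M=64\rho(g)$. If $H(\mathbb R)$ has no compact factor, we also allow the value $M=\exp(202)$.

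**Lemma 4.3.** Suppose that all factors in $I$ are standard, that $r_i$ is constant on $\Gamma_Z$-orbits, and that
$$\sum_{\sigma\in\Sigma_i}r_\sigma\ge M\,|\Sigma_i|\qquad(i\in I).$$
Then $w_R(\gamma)\ge1$ for every branch divisor.

*Proof.* The actions of $\gamma$ and of the Galois group on the places commute. Choose a joint orbit $\Sigma$ such that $\gamma$ is non-trivial on $\bigoplus_{\sigma\in\Sigma}\mathfrak h_\sigma$, and restrict everything to this sum.

The set $\Sigma$ consists of some number $a$ of $\gamma$-orbits, of a common length $\ell$. The Galois group permutes them transitively. We have $\sum_\Sigma r_\sigma\ge Ma\ell$. In particular, $r_\sigma\ge M$ on one of the $\gamma$-orbits, which we call $O$.

Put $\delta=\gamma^\ell$. It preserves each place and the grading (4). By the description of outer automorphisms through the Dynkin diagram, $\delta$ acts on a non-zero $P_\sigma$ either as in Lemma 4.2 or, for $\mathfrak{sl}_n$, by interchanging $E'$ and $E''$. So Lemma 4.2 always applies to $\delta^2$.

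*Case 1: $\delta^2\ne1$.* Let $m>1$ be the order of an eigenvalue of $\delta^2$. Then $\varphi(m)\le\dim\mathfrak h\le3g^2$. For each $\gamma$-orbit, consider the set of primitive $m$-th roots of unity that are eigenvalues of $\delta^2$ on its places. These $a$ sets are permuted transitively by the Galois group. Hence they have equal size, at least $\varphi(m)/a$, and they cover each primitive root equally often.

Each set therefore contains some $\mathbf e(w)$ with $\|w\|\ge\varphi(m)/(2am)$. At a non-compact place,
$$\mathfrak h_\sigma=P_\sigma\oplus[P_\sigma,P_\sigma^-]\oplus P_\sigma^-,$$
and $P^-_\sigma$ is dual to $P_\sigma$. So every eigenvalue $\mathbf e(w)$ on $\mathfrak h_\sigma$ has $\|w\|\le2\chi_\sigma$, where $\chi_\sigma$ is the number attached to $\delta^2$ in Lemma 4.2. That lemma and (3) give
$$w_R(\gamma)\ge\frac1{16\ell}\sum_{\sigma\in\Sigma}r_\sigma\chi_\sigma\ge\frac{M\varphi(m)}{64m}.\tag{7}$$
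This is at least $1$ for $M=64\rho(g)$.

If no place is compact, we can argue differently. The product of $|1-\zeta|$ over the primitive $m$-th roots of unity is at least $1$, and $|1-\zeta|\le4\pi\chi_\sigma$ for each eigenvalue $\zeta$ on $\mathfrak h_\sigma$. Hence the geometric mean of the $\chi_\sigma$ is at least $1/(4\pi)$. The geometric mean of the $r_\sigma$ is at least $M^{1/a}$, since all $r_\sigma\ge1$. The first inequality of (7) now gives
$$w_R(\gamma)\ge\frac{aM^{1/a}}{64\pi}\ge\frac{\log M}{64\pi},$$
which is at least $1$ for $M=\exp(202)$.

*Case 2: $\delta^2=1$ and $\delta\ne1$.* By conjugation, $\delta$ is non-trivial on every place in $\Sigma$, and so on $P_\sigma$ for $\sigma\in O$. If Lemma 4.2 applies to $\delta$, it gives $w_{R_\sigma}(\delta)\ge r_\sigma/16\ge1$.

Otherwise $\delta(v'\otimes v'')=Bv''\otimes Av'$ for isomorphisms $A$ and $B$, and $\delta^2=1$ forces $BA=\pm1$. The subspace $K'\otimes AK'\subset U_\sigma$ is then $\delta$-stable. Its $(-1)$-eigenspace has dimension at least $\binom{r_\sigma}2$, so again $w_{R_\sigma}(\delta)\ge1$.

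Summing over the $\ell$ places of $O$ and using (3) gives $w_R(\gamma)\ge1$.

*Case 3: $\delta=1$.* Then $\ell\ge2$. Use $\gamma$ to identify the pairs $(P_\sigma,R_\sigma)$ for $\sigma\in O$. Then $\gamma$ acts on $P_\sigma^{\oplus\ell}$ by the cyclic shift, and the tangent space is $U_1\oplus\dots\oplus U_\ell$ with $U_j=K'_j\cdot E''+E'\cdot K''_j$.

The kernel of the summation map to $P_\sigma$ is spanned by eigenvectors of weight at least $1/\ell$. It meets the tangent space in dimension at least $\sum_{j\ge2}\dim(U_1\cap U_j)$. Each $U_1\cap U_j$ contains $K'_1\cdot K''_j$, which has dimension at least $r_\sigma-1$. By (2),
$$w_R(\gamma)\ge\frac{\ell-1}\ell(M-1)\ge1.\qquad∎$$

## 5. General type results

**Theorem 5.1: The Hodge generic case.** Put $s=12$ if $\Gamma\subset\mathrm{Sp}(2g,\mathbb Z)$, and $s=14.2$ otherwise. Let $Z\subset\mathcal A_\Gamma$ be Hodge generic. If
$$\dim Z\ge u(r)>sg/2$$
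for some $r\le g$, then $Z$ is of general type.

*Proof.* Take $I=I_0$, so that $X$ is a model of $Z$. Let $R$ be the cone of tensors of rank at most $r$. Since $u(r)\le rg$, we have $r\ge7$. The element $\gamma$ of a branch divisor lifts to an element of finite order of $\mathrm{Sp}(2g,\mathbb Q)\setminus\{\pm1\}$. Hence $w_R(\gamma)\ge1$ by Lemma 4.1.

Let $\lambda$ be the Hodge class on $Y$. We have $c_1(\mathcal P)=(g+1)\lambda$, so Theorem 3.6 gives
$$\pi^*(K_X+\partial_c)\ge\frac{2u(r)}g\,\lambda.$$

Choose a $\Gamma$-stable lattice in $V$, taking $\mathbb Z^{2g}$ if $\Gamma\subset\mathrm{Sp}(2g,\mathbb Z)$. At a cusp, one of $\pm(1+N)$ belongs to $\Gamma$, so $N$ is integral. Proposition 2.3 now gives
$$\pi^*K_X\ge\Big(\frac{2u(r)}g-s\Big)\lambda.$$
The right side is big and $\pi$ is finite, so $K_X$ is big. ∎

*Proof of Theorem A.* Since $u(g)\ge\dim Z>sg/2$, there is a least $r\le g$ with $u(r)>sg/2$. Note that $u(r)-u(r-1)=g-r+1$. For $s=12$ this gives $u(r)\le7g$.

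For $s=14.2$ we have $r\ge8$. If $r=8$, then $u(r)\le8g$. If $r\ge9$, then $8g-28\le7.1g$, so $g\le31$ and $u(r)\le8.1g-8\le8g$. In all cases Theorem 5.1 applies. ∎

For Theorem B we need a measure of the size of a factor. If $\mathfrak h_i$ has a compact place, put $g_i=\operatorname{rk}\mathfrak h_i$, the absolute rank. Otherwise put $V_i=\mathfrak h_iV$ and $g_i=\frac12\dim V_i$.

**Lemma 5.2.** If $\mathfrak h_i$ has no compact place, then all other factors act trivially on $V_i$. Moreover, $g_i\ge\operatorname{rk}\mathfrak h_i$ for all $i$, and $\sum g_i\le g$.

*Proof.* Suppose that places of $\mathfrak h_i$ and of another factor $\mathfrak h_j$ both act non-trivially on one irreducible summand. After a Galois conjugation, the place of $\mathfrak h_j$ is non-compact. This contradicts (S1).

Hence $V$ is the orthogonal sum of the symplectic subspaces $V_i$ and a complement. Each $\mathfrak h_i$ without a compact place acts faithfully on $V_i$, and the sum of the other factors acts faithfully on the complement. Both inequalities follow by comparing ranks. ∎

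*Proof of Theorem B.* We may assume $\dim Z>0$. Put $c=2M+2$ and $g_J=\sum_{i\in J}g_i$. For $M=64\rho(g)$ we have $cg\le b(g)$.

*Choice of $I$.* The number $d_J$ is the dimension of the sum of the images of the cotangent spaces of the $D_i$, $i\in J$, in a general cotangent space of $\tilde Z$. So $J\mapsto d_J-cg_J$ is submodular, and the sets minimising it are closed under unions. Let $J_0$ be the largest of them and put $I=I_0\setminus J_0$. This set is $\Gamma_Z$-stable. Comparing $J_0$ with $\emptyset$ and with $J_0\cup J$ gives
$$\dim Z-d_I\le d_{J_0}\le cg,\qquad d_J\ge d_{J_0\cup J}-d_{J_0}\ge cg_J\quad(J\subset I).\tag{8}$$

If $I$ is empty, let $Z'$ be a point. Otherwise let $Z'=Z_I$. If $H$ is $\mathbb Q$-simple and $\dim Z>cg$, then $I=I_0$ and $Z'$ is birational to $Z$. It remains to show that $Z_I$ is of general type.

*Choice of $R$.* For $i\in I$ we have $\dim D_i\ge cg_i>2\operatorname{rk}\mathfrak h_i$, so $\mathfrak h_i$ is standard. Let $n$ be as in §4.2 and put $f=|\Sigma_i|$. Then $nf\le2\operatorname{rk}\mathfrak h_i\le2g_i$. Let $r_i$ be the least integer for which
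$$n\sum_{\sigma\in\Sigma_i}r_\sigma\ge2Mg_i.\tag{9}$$
It exists and satisfies $r_i\le\max p_\sigma\le n/2$, because $n\sum p_\sigma\ge\dim D_i\ge cg_i$. It is constant on $\Gamma_Z$-orbits.

By minimality and (6), $u_{\{i\}}\le2Mg_i+nf\le cg_i$. So $u_J\le d_J$ for all $J\subset I$, by (8). Also (9) implies the hypothesis of Lemma 4.3. Theorem 3.6 therefore gives
$$\pi^*(K_X+\partial_c)\ge\mu.$$

*The class $\mu$.* At a non-compact place, let $\lambda_\sigma$ be the rational divisor class attached to the character $\det E'=\det E''$. In the three cases, $c_1(\mathcal P_\sigma)$ is $n\lambda_\sigma$, $(p_\sigma+1)\lambda_\sigma$ or $(p_\sigma-1)\lambda_\sigma$. The coefficient is always at least $n/4$. Thus each $\lambda_\sigma$ is nef, and their sum is big. By (6), the coefficient of $\lambda_\sigma$ in $\mu$ is at least
$$\frac{nr_\sigma}{4p_\sigma}\ge\frac{r_i}2,\tag{10}$$
where we used $p_\sigma\le n/2$ and $r_i\le n/2$.

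*The cusps.* Let $V^\circ$ be the sum of the $V_i$ over those $i\in I$ that have no compact place. By Lemma 5.2, its Hodge structure depends only on the point of $D_I$. By (S1) and (S2), $V_i\otimes\mathbb C$ consists of $\nu_i$ standard or dual standard representations for each place, where $2g_i=\nu_inf$. So $V^\circ$ gives a variation on $Y^0$ with Hodge class
$$\lambda^\circ=\sum_i\nu_i\sum_{\sigma\in\Sigma_i}\lambda_\sigma.$$
By (9), we have $r_i\ge M\nu_i\ge64\nu_i$ for these factors.

A factor with a compact place contains no non-zero rational nilpotent element. Hence the element $N$ of a cusp acts non-trivially on $V^\circ$. The group
$$\{h\in H_I(\mathbb Q):\operatorname{Ad}h\in\Gamma_I\}$$
contains $\Gamma\cap H_I(\mathbb R)^+$ with finite index, so it preserves a lattice in $V^\circ$. It also contains $\exp N$ for every cusp, and $\exp N=1+N$ on $V^\circ$. With this lattice, Proposition 2.3 gives $14.2\,\lambda^\circ\ge\pi^*\partial_c$. If $V^\circ=0$, there are no cusps and this inequality is trivial.

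Altogether, $\pi^*K_X\ge\mu-14.2\,\lambda^\circ$. By (10), the right side is a combination of all the $\lambda_\sigma$ with positive coefficients. Hence $K_X$ is big.

The last assertion of the theorem follows by taking $M=\exp(202)$. ∎

We conclude with some consequences. The first is the sharp form of the theorems of Weissauer and Cadorel.

**Corollary 5.3: Small codimension.** Every subvariety of $\mathcal A_g$ of codimension at most $g-2$ is of general type if $g\ge14$. The same holds for every $\mathcal A_\Gamma$ if $g\ge16$.

*Proof.* A classical place of rank $k$ contributes at most $k(k+1)/2$ to $\dim D$, and the ranks add up to at most $g$. The algebra $\mathfrak{sp}_{2g}$ has no proper simple subalgebra of rank $g$. So $H\ne\mathrm{Sp}_{2g}$ implies $\dim D\le\binom g2+1$. Thus a subvariety of codimension at most $g-2$ is Hodge generic.

Its dimension is at least $\binom g2+2$. This is at least $7g$ for $g\ge15$, and at least $8g$ for $g\ge17$. The remaining cases follow from Theorem 5.1, with $r=9$ for $g=14$ and $r=10$ for $g=16$. ∎

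**Corollary 5.4.**

1. Every unirational or rationally connected subvariety of $\mathcal A_\Gamma$ has dimension at most $b(g)$.
2. If $\kappa(Z)\ge0$, then $\kappa(Z)\ge\dim Z-b(g)$.
3. Assume the Bombieri–Lang conjecture over finitely generated fields of characteristic zero. For any number field $k$, the Zariski closure of $\mathcal A_g(k)$ has dimension at most $b(g)$, and its Hodge generic components have dimension less than $7g$.

*Proof.* A rationally connected variety dominates no variety of general type of positive dimension. This gives (1). Statement (2) follows from the additivity of Kodaira dimension over a base of general type [Ka, Theorem 3].

For (3), let $Z$ be a component of the closure. Then $Z$ and $Z'$ have dense sets of points over a finitely generated field. By the conjecture, $Z'$ is a point, and $Z$ is not of general type unless it is a point. Now apply Theorems A and B. ∎

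**Corollary 5.5.** Let $C$ be as in Theorem B. Suppose that $Z\subset\mathcal A_\Gamma$ is not complete, that its very general member is a simple abelian variety, and that $\dim Z>Cg$. Then $Z$ is of general type.

*Proof.* Since $Z$ is not complete, $H(\mathbb Q)$ contains a non-trivial unipotent element. So some factor $\mathfrak h_i$ has no compact place. The subspace $V_i$ is a Hodge substructure, and simplicity gives $V_i=V$. By Lemma 5.2 we have $\mathfrak h=\mathfrak h_i$, and Theorem B applies. ∎

**Remark 5.6.** The table shows the dimension from which Theorem 5.1 gives general type for Hodge generic subvarieties, compared with the bound in [Ca].

| $g$ | 14 | 16 | 20 | 30 | 50 | 100 |
|---|---|---|---|---|---|---|
| $\dim\mathcal A_g$ | 105 | 136 | 210 | 465 | 1275 | 5050 |
| [Ca], principal | 103 | 132 | 202 | 447 | 1237 | 4962 |
| Theorem 5.1, principal | 90 | 100 | 132 | 189 | 329 | 679 |
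| Theorem 5.1, any polarisation | 102 | 115 | 144 | 234 | 372 | 772 |

**Remark 5.7.** Products of copies of $\mathcal A_5$ give unirational subvarieties of $\mathcal A_g$ of dimension $15\lfloor g/5\rfloor$. The largest dimension of a unirational subvariety therefore lies between $3g-12$ and $b(g)$. The factor $\log\log g$ enters only through (7), and only when the monodromy group has a compact factor. We do not know whether it can be removed.

## 6. Appendix: Technical lemmata

In the first two lemmata, $R\subset P$ is an irreducible closed cone of dimension $u$ and degree $e$, with general tangent space $U$. A basis $(\xi_j)$ of $P$ and real weights $w_j$ are given. Put $w(S)=\sum_{j\in S}w_j$, and let $w_{\min}$ be its minimum over the admissible sets.

**Lemma 6.1.** If all $w_j\in[0,1)$, then $w_{\min}=\int_0^1\dim(U\cap P_{>t})\,dt$.

*Proof.* We have $w(S)=\int_0^1\#\{j\in S:w_j>t\}\,dt$. By $(*)$, the integrand is at least $\dim(U\cap P_{>t})$.

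To obtain equality, run through the coordinates in order of increasing weight. Keep each one that is independent on $U$ of those already kept. The resulting set is admissible and has exactly $u-\dim(U\cap P_{>t})$ elements of weight at most $t$. ∎

The next lemma belongs to the theory of Chow polytopes [KSZ].

**Lemma 6.2.** Every monomial in the $\xi_j$ that occurs in $\mathrm{Ch}_R$ has weight at least $e\,w_{\min}$.

*Proof.* By continuity and scaling, we may assume that the $w_j$ are integers and that they separate the characters of the diagonal torus occurring in $\operatorname{Sym}^e\Lambda^uP$. Let $t\in\mathbb C^*$ act by $\xi_j\mapsto t^{w_j}\xi_j$.

The part of $\mathrm{Ch}_R$ of lowest weight is the Chow form of the cycle $\lim_{t\to0}tR$. It is an eigenvector of the torus. So the limit cycle is torus invariant, and is a sum of $e$ coordinate subspaces $\mathbb C^{S_1},\dots,\mathbb C^{S_e}$. The lowest weight is then $\sum_kw(S_k)$.

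Suppose that a non-zero polynomial in the coordinates indexed by $S_k$ vanishes on $R$. Its initial form involves only these coordinates and vanishes on the limit cycle, hence on $\mathbb C^{S_k}$. This is impossible. So every $S_k$ is admissible. ∎

**Lemma 6.3.** For $m\ge3$, the points $\|a/m\|$ with $\gcd(a,m)=1$ cut $[0,\frac12]$ into intervals of length at most $\frac13$.

*Proof.* If $m$ is odd, then $[m/6,m/3]$ contains an integer that is a power of $2$, possibly $1$. This gives a point in $[\frac16,\frac13]$, which suffices.

If $m\equiv2\pmod4$, the primitive $m$-th roots of unity are the negatives of the primitive $(m/2)$-th roots. The points are those for $m/2$, reflected about $\frac14$.

If $4\mid m$, the set of points is symmetric about $\frac14$. For a primitive root $\zeta$, the number $1-\zeta^2$ is a non-zero algebraic integer, so one of its conjugates has absolute value at least $1$. This gives a point in $[\frac1{12},\frac5{12}]$. That point and its mirror image suffice. ∎

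## References

- [An] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).
- [ACZ] Y. André, P. Corvaja, U. Zannier, *The Betti map associated to a section of an abelian scheme*, with an appendix by Z. Gao, Invent. Math. 222 (2020).
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [Ca] B. Cadorel, *Subvarieties of quotients of bounded symmetric domains*, arXiv:1809.10978.
- [De] P. Deligne, *Variétés de Shimura: interprétation modulaire, et techniques de construction de modèles canoniques*, Proc. Sympos. Pure Math. 33, Part 2 (1979).
- [dJS] R. de Jong, F. Shokrieh, *Faltings height and Néron–Tate height of a theta divisor*, arXiv:1810.02637.
- [Fa] G. Farkas, *The covering genus of the moduli space of curves*, arXiv:2612.11623.
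- [FR] G. Farkas, R. Rimányi, *Quadric rank loci on moduli of curves and K3 surfaces*, arXiv:1707.00756.
- [Fr] E. Freitag, *Holomorphic tensors on subvarieties of the Siegel modular variety*, in Automorphic Forms of Several Variables, Progr. Math. 46 (1984).
- [GMST] S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, *Compact subvarieties of the moduli space of complex abelian varieties*, arXiv:2404.06009.
- [HM] S. Horinaga, Y. Maeda, *The Kodaira dimension of modular varieties of tube type*, arXiv:2611.41633.
- [Ka] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).
- [KR] B. Kostant, S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).
- [KSZ] M. Kapranov, B. Sturmfels, A. Zelevinsky, *Chow polytopes and general resultants*, Duke Math. J. 67 (1992).
- [Mo] B. Moonen, *Linearity properties of Shimura varieties I*, J. Algebraic Geom. 7 (1998).
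- [MPT] N. Mok, J. Pila, J. Tsimerman, *Ax–Schanuel for Shimura varieties*, Ann. of Math. 189 (2019).
- [Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).
- [Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).
- [Sh] E. Schellhammer, *The Kodaira dimension of Siegel modular varieties of genus 3 or higher*, arXiv preprint (2004).
- [Ta] Y.-S. Tai, *On the Kodaira dimension of moduli spaces of abelian varieties with non-principal polarizations*, in Abelian Varieties (Egloffstein, 1993), de Gruyter (1995).
- [Wa] H. Wang, *The Kodaira dimension and minimal models of $\mathcal A_6$*, arXiv:2610.40136.
- [We] R. Weissauer, *Untervarietäten der Siegelschen Modulmannigfaltigkeiten von allgemeinem Typ*, Math. Ann. 275 (1986).
- [Za] Yu. G. Zarhin, *A finiteness theorem for unpolarized Abelian varieties over number fields with prescribed places of bad reduction*, Invent. Math. 79 (1985).
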